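\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\setlist[itemize]{leftmargin=*,parsep=0cm,itemsep=2pt,topsep=2pt}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nm}{\mathrm{N}}
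\newcommand{\Epr}{E^{\mathrm{pr}}}

\title{Frobenius trace fields -- growth and sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_0$ be a smooth, geometrically connected curve over $\F_q$. The Frobenius traces of an irreducible $\ell$-adic local system on $X_0$ with determinant of finite order generate a number field, the Hecke field of the corresponding cusp form. We prove that the number of tame local systems of rank $r$ for which this field has degree $\leq d$ is bounded by a polynomial in $d$ and $\log q$, which depends only on $r$ and on the first Betti number of the curve. We deduce a weak form of the function field analogue of Maeda's conjecture, namely that Hecke fields grow like a power of the number of cusp forms. On any projective curve of genus $g\geq 2$ over a large finite field, almost all local systems of rank $r\geq 2$ have a trace field of degree $>q^{c}$, however they are twisted, with $c>0$ depending only on $r$. We also obtain power lower bounds for the simple factors of Drinfeld modular Jacobians. The proofs combine a quantitative rigidity theorem modulo $\ell$ with the recent zero-free half-plane for Dedekind zeta functions.
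\begin{center}\scriptsize 2020 \textit{Mathematics Subject Classification.} Primary: 14F20, 11F80; Secondary: 11G09, 11R42.\end{center}
\end{abstract}

\maketitle

\section{Introduction}

Let $X_0$ be a smooth, geometrically connected curve over a finite field $\F_q$ of characteristic $p$. Let $X$ be its base change to $\overline{\F}_q$ and $b$ the first Betti number of $X$. Fix a prime $\ell_0\neq p$. For $r\geq 1$, write $\cL_r(X_0)$ for the set of isomorphism classes of irreducible, tamely ramified, lisse $\Qb_{\ell_0}$-sheaves of rank $r$ on $X_0$ whose determinant has finite order. By \cite{Laf}, every $V\in\cL_r(X_0)$ corresponds to a cusp form on $\GL_r$, and its Frobenius traces generate a number field $E(V)$. This is the trace field of $V$, or the Hecke field of the form. The group $\Gal(\Qb/\Q)$ acts on $\cL_r(X_0)$, and the orbit of $V$ has $[E(V):\Q]$ elements.

One can inflate $E(V)$ by twisting $V$ with a character of large order, so we also use a smaller field. Let $\cE_r(X_0)$ be the set of isomorphism classes of irreducible tame local systems of rank $r$ on $X$ which are fixed by Frobenius. Every $\cV\in\cE_r(X_0)$ comes from some $V\in\cL_r(X_0)$. Its \emph{projective trace field} $\Epr(\cV)\subset E(V)$ is the fixed field of those $\sigma\in\Gal(\Qb/\Q)$ for which $V^\sigma$ and $V$ differ on $X$ by a rank one twist. It is unaffected by twists and by finite extensions of $\F_q$ (Subsection \ref{Sub:Proj}).

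Our two main results are the following.

\begin{theorem}\label{Th:Growth}
For every $r\geq 2$ there is a constant $c>0$ with the following property. Assume that $X_0$ is projective of genus $g\geq 2$ and that $q$ is large enough in terms of $g$ and $r$. Then
$$[\Epr(\cV):\Q]>q^{c}$$
for all $\cV\in\cE_r(X_0)$ outside a subset of proportion at most $q^{1-g}$.
\end{theorem}

Maeda's conjecture \cite{HM} predicts that the cuspidal eigenforms of level one and given weight make up a single Galois orbit. Its analogue over function fields predicts that trace fields are generically as large as the symmetries of the situation allow; see \cite{Lam2}. For instance, in rank two on a line with four punctures, Kontsevich's computations almost always give four fields of degree about $q/4$ (\cite[\S 0.1]{Kon}, \cite[\S 1.1]{Lam1}). The degree of $\Epr(\cV)$ is at most $|\cE_r(X_0)|$, which in the projective case is asymptotic to $q^{(g-1)r^2+1}$ \cite{Yu}. Theorem \ref{Th:Growth} therefore gives the predicted order of magnitude for the logarithm of the degree. It does so for every curve, and uniformly in $p$.

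\begin{theorem}\label{Th:Count}
For every $r\geq 1$ there is a constant $A\geq 1$ such that, for all $q$, all $X_0$ and all real $d\geq 1$,
$$\big|\{V\in\cL_r(X_0)\;:\;[E(V):\Q]\leq d\}\big|\;\leq\;\big(3(b+1)\,d\log q\big)^{A(b+1)}.$$
\end{theorem}

The dependence on $d$ has the right shape. Indeed, if $d$ is an integer prime to $p$ and Frobenius acts trivially on $\HH^1(X,\Z/d)$, there are already $d^{b+1}$ characters of order dividing $d$.

\medskip
\noindent The following results in this direction were available.
\begin{itemize}
\item (\ref{Th:Growth}.1) Litt \cite{Litt} proved that a fixed curve carries only finitely many semisimple arithmetic local systems of given rank with coefficients in a given finite extension of $\Q_\ell$. Hence, on a fixed curve, degrees of trace fields are unbounded as the constant field grows.
\item (\ref{Th:Growth}.2) Lam \cite{Lam1} lets the curve vary, with $p$, the genus and the number of punctures fixed. For local systems of rank two with infinite monodromy at the punctures, he proved that only finitely many trace fields of bounded degree are unramified at $p$.
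\item (\ref{Th:Growth}.3) Over $\Q$, unboundedness of Hecke fields in the level $N$ is due to Serre \cite{Serre}. Quantitative versions can be found in \cite{LS}, \cite{BPR}; those valid for all $N$ are at most of the order of $\log\log N$.
\end{itemize}
Neither (\ref{Th:Growth}.1) nor (\ref{Th:Growth}.2) comes with a rate. We know of no earlier power lower bound of the kind given by Theorem \ref{Th:Growth}, even in rank two.

\medskip
The tame fundamental group of $X_0$ is generated by $b+1$ elements, whatever $q$ is. So it has only $\ell^{O(b+1)}$ representations of rank $r$ over $\F_\ell$, and one can try to count sheaves through the reductions of their companions. A prime of $E(V)$ above a \emph{fixed} $\ell$ may have norm $\ell^{d}$, which would lead to a count exponential in $d$. We therefore let the prime depend on $V$. It has to be of degree one, it has to be small, and $V$ has to be determined by its reduction there. Small primes of degree one are provided by the following recent result.
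\begin{itemize}
\item (Fact \ref{Zeta}) No Dedekind zeta function vanishes for $\mathrm{Re}(s)>31/32$.
\end{itemize}
This is a theorem of Cureton and Thorner \cite{CT}, extending \cite{OAI}; see also \cite{Liu}. It is at present a preprint, and we use it as a black box. Any fixed abscissa $<1$ would give Theorems \ref{Th:Growth} and \ref{Th:Count}, with other constants.

It remains to bound the discriminant of the trace field and the set of primes at which the reduction fails to determine $V$. This is the content of our main technical result, which does not depend on Fact \ref{Zeta}. Call $V$ \emph{projectively connected} if the Zariski closure of its monodromy in $\PGL_r$ is connected, and write $\End^0$ for endomorphisms of trace zero.

\begin{theorem}\label{Th:Rigid}
Let $V\in\cL_r(X_0)$ be projectively connected, with $[E(V):\Q]\leq d$. There exist an extension $E'$ of $E(V)$ of degree $\leq r$ and a non-zero $\delta\in\cO_{E'}$, divisible by $2rp$, with the following properties.
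\begin{itemize}
\item (\ref{Th:Rigid}.1) With implied constants depending only on $r$,
$$\log|\Delta_{E'}|\ll d^2\log\big(q(b+1)\big),\qquad \log|\Nm_{E'/\Q}(\delta)|\ll d\,(b+1)\log q.$$
\item (\ref{Th:Rigid}.2) For every prime $\lambda\nmid\delta$ of $E'$, the $\lambda$-adic companion of $V$ is defined over $E'_\lambda$ and contains a stable lattice $\Lambda$ such that
$$\HH^i\big(\pi_1(X_0),\End^0(\Lambda/\lambda\Lambda)\big)=0,\qquad i=0,1.$$
\end{itemize}
\end{theorem}

For a fixed $V$, rigidity at all but finitely many primes is a familiar phenomenon: see \cite{Cad}, and \cite{Wes} for modular forms over $\Q$. What we need is the bound on $\delta$. To treat the torsion in $\HH^1$, we use the technique of Cadoret, Hui and Tamagawa \cite[\S 5]{CHT}, which follows the action of Frobenius from the geometric invariants modulo $\ell$ to this torsion and confronts it with weights. Residual irreducibility is not required, because we choose the lattice in the manner of Ribet \cite{Rib}. The idea of controlling degrees of number fields by counting solutions modulo many primes, under a hypothesis on zeta functions, appears in the work of Breuillard and Varj\'u on random polynomials \cite{BV}.

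\medskip
In rank two the exponents are easily made explicit. We show that almost all of the Jacobian of a Drinfeld modular curve of prime level, of degree between $3$ and $q^{1/100}$, consists of simple factors of dimension $>q^{1/1000}$. The same exponent works in Kontsevich's example (Corollary \ref{Cor:Rank2}). These exponents are far from the conjectural ones, and we do not prove the function field Maeda conjecture itself.

\medskip
The paper has three parts. Part I (Sections 2--5) reduces Theorem \ref{Th:Count} to projectively connected sheaves and proves Theorem \ref{Th:Rigid}. Part II (Sections 6--7) brings in the zeta function and completes the proof of Theorem \ref{Th:Count}. Part III (Sections 8--9) contains the proof of Theorem \ref{Th:Growth} and the applications in rank two.

\bigskip
\begin{center}\textbf{PART I: WEIGHTS AND RIGIDITY}\end{center}

\section{Notation, conventions}

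\subsection{} Constants implied by $\ll$ and $O$ depend only on $r$, unless otherwise stated. We view $\Qb$ as a subfield of $\Qb_{\ell_0}$ and fix an isomorphism $\Qb_{\ell_0}\simeq\C$. For a number field $L$, we write $\cO_L$ for its ring of integers and $\Delta_L$ for its discriminant. The \emph{house} of an algebraic number is the largest absolute value of its complex conjugates. A prime $\lambda$ of $L$ above $\ell$ is called \emph{split} if $L_\lambda=\Q_\ell$. The split primes above $\ell$ correspond bijectively to the embeddings $L\hookrightarrow\Q_\ell$.

\subsection{} We identify lisse sheaves with representations of the fundamental group and omit base points. The tame quotient of $\pi_1$ is written $\pi_1^t$, and $F$ is the geometric Frobenius of $\F_q$. A point $y\in X_0(\F_{q^n})$ defines a Frobenius element $F_y\in\pi_1(X_0)$, up to conjugacy. For a lisse sheaf $V$, put
$$P_{V,y}(T)=\det(T-F_y\,|\,V),\qquad t_V(y)=\Tr(F_y\,|\,V).$$
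The field $E(V)$ is generated by the $t_V(y)$ for all $n$ and $y$. By Newton's formulae it contains the coefficients of the $P_{V,y}$. The \emph{monodromy group} of $V$ is the Zariski closure of the image of $\pi_1(X_0)$; the \emph{geometric} one is that of the image of $\pi_1(X)$.

\section{Some consequences of the Langlands correspondence and of Weil II}

\begin{fact}[{\cite[Th.~VII.6]{Laf}}]\label{Laf}
Let $V\in\cL_r(X_0)$. Then $E(V)$ is a number field, and the following hold.
\begin{itemize}
\item (\ref{Laf}.1) If $y\in X_0(\F_{q^n})$ and $\alpha$ is a root of $P_{V,y}$, then all complex conjugates of $\alpha$ have absolute value $1$, and $q^{rn}\alpha$, $q^{rn}\alpha^{-1}$ are algebraic integers.
\item (\ref{Laf}.2) For every prime $\ell\neq p$ and every embedding $\sigma:E(V)\hookrightarrow\Qb_\ell$, there is an irreducible lisse $\Qb_\ell$-sheaf $V^\sigma$ on $X_0$ such that $P_{V^\sigma,y}=\sigma(P_{V,y})$ for all $y$.
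\end{itemize}
\end{fact}

By the Chebotarev density theorem, the \emph{companion} $V^\sigma$ is unique up to isomorphism and its determinant has finite order. If $\lambda\nmid p$ is a prime of a number field containing $E(V)$, the $\lambda$-adic companion is the one given by the embedding into the completion at $\lambda$.

\begin{fact}[{\cite[1.3.9, 1.3.12, 3.3.1]{Weil2}}]\label{Del}\leavevmode
\begin{itemize}
\item (\ref{Del}.1) For $V\in\cL_r(X_0)$, the geometric monodromy group has finite index in the monodromy group $G$, and $G^\circ$ is semisimple.
\item (\ref{Del}.2) If $R$ is lisse and pure of weight $0$ on $X_0$, then $\HH^i_c(X,R)$ has weights $\leq i$.
\end{itemize}
\end{fact}

Let $R$ be tame, pure of weight $0$ and of rank $m$. The Grothendieck--Ogg--Shafarevich formula gives $\dim\HH^1_c(X,R)\leq mb$. Moreover $\dim\HH^0_c(X,R)\leq m$ and $\HH^2_c(X,R)=R_{\pi_1(X)}(-1)$. The trace formula and (\ref{Del}.2) thus yield
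\begin{equation}\label{Eq:Sum}
\Big|\sum_{y\in X_0(\F_{q^n})}t_R(y)-q^n\,\Tr\big(F^n\,|\,R_{\pi_1(X)}\big)\Big|\leq m(b+1)q^{n/2}.
\end{equation}

\begin{fact}[{\cite[XIII, 2.12]{SGA1}}]\label{Gen}
The group $\pi_1^t(X)$ is topologically generated by $b$ elements. Hence $\pi_1^t(X_0)$ is topologically generated by $b+1$ elements.
\end{fact}

\begin{lemma}\label{Lem:Comp}
The companions of $V\in\cL_r(X_0)$ are tame. If $V$ is geometrically irreducible, so are its companions.
\end{lemma}

\begin{proof}
The $L$-function of $V^\sigma$ is obtained from that of $V$ by applying $\sigma$. So the two sheaves have the same Euler characteristic, hence the same sum of Swan conductors, which is $0$.

The restriction of an irreducible sheaf to $X$ is semisimple, and the dimension of its endomorphism algebra is that of $\HH^2_c(X,\End(-))$. By (\ref{Del}.2), this is the number of inverse poles of weight $2$ of the $L$-function of $\End(-)$. This number is the same for $V$ and $V^\sigma$.
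\end{proof}

In particular $V\mapsto V^\sigma$ defines the action of $\Gal(\Qb/\Q)$ on $\cL_r(X_0)$ used in the introduction. The stabilizer of $V$ is $\Gal(\Qb/E(V))$.

\section{Preliminary reductions}

For projectively connected sheaves we shall prove the following explicit bound.

\begin{theorem}\label{Th:Conn}
There is a constant $C\geq 1$, depending only on $r$, with the following property. Let $d\geq 1$ and put
$$x=C\Big(\big(d^2\log(q(b+1))\big)^{32}+d\,(b+1)\log q\Big).$$
Then at most $16\,r\,d\,x^{r^2b+1}$ projectively connected sheaves $V\in\cL_r(X_0)$ satisfy $[E(V):\Q]\leq d$.
\end{theorem}

The purpose of this section is to show that this is enough.

\begin{proposition}\label{Prop:Red}
Theorem \ref{Th:Conn} implies Theorem \ref{Th:Count}.
\end{proposition}

\subsection{Passing to a cover of bounded degree}

\begin{lemma}\label{Lem:Jordan}
There is an integer $J$, depending only on $r$, with the following property. Every algebraic subgroup $G\subset\GL_r(\C)$ with $G^\circ$ semisimple contains a finite abelian subgroup $Z$ which centralizes $G^\circ$ and satisfies $[G:G^\circ Z]\leq J$.
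\end{lemma}

\begin{proof}
Let $Z'$ be the centralizer of $G^\circ$ in $G$. It is finite, because the center of $G^\circ$ is. The quotient $G/G^\circ Z'$ embeds into the group of outer automorphisms of $G^\circ$. The latter acts faithfully on the Dynkin diagram, which has fewer than $r$ vertices, so $[G:G^\circ Z']\leq r!$. By Jordan's theorem, $Z'$ has an abelian subgroup $Z$ of index bounded in terms of $r$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:Red}}
Let $V\in\cL_r(X_0)$ with $[E(V):\Q]\leq d$. By (\ref{Del}.1), Lemma \ref{Lem:Jordan} applies to its monodromy group $G$. The inverse image of $G^\circ Z$ in $\pi_1^t(X_0)$ defines a connected tame cover $X_0'\to X_0$ of degree $\leq J$. The curve $X_0'$ is geometrically connected over a field with $q'\leq q^J$ elements. By the Hurwitz formula, its geometric first Betti number is $b'\leq Jb$. Every open subgroup of index $\leq J$ is the stabilizer of $1$ for some action on $\{1,\dots,J\}$. So, by Fact \ref{Gen}, there are at most $(J!)^{b+1}$ possibilities for $X_0'$.

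Write $V|_{X_0'}=W_1\oplus\dots\oplus W_m$ with the $W_i$ irreducible. The monodromy group of $W_i$ is the image of $G^\circ Z$. The group $Z$ acts on $W_i$ by scalars of finite order, and $G^\circ$ acts with trivial determinant. Hence $W_i$ is a projectively connected member of $\cL_{r_i}(X_0')$, for some $r_i\leq r$.

For $\sigma\in\Gal(\Qb/E(V))$, the sheaves $\bigoplus W_i^\sigma$ and $\bigoplus W_i$ have the same Frobenius polynomials. So $\sigma$ permutes the isomorphism classes of the $W_i$, and $[E(W_1):\Q]\leq rd$. Finally, $V$ is a constituent of the sheaf induced from $W_1$, which has rank $\leq Jr$. A given pair $(X_0',W_1)$ therefore arises from at most $J$ sheaves $V$.

Put $B=3(b+1)d\log q$, so that $B\geq 2$. When Theorem \ref{Th:Conn} is applied to $X'_0$, with rank $r_1$ and degree $rd$, the parameter $x$ is $O(B^{64})$. Hence, for some $C'\geq 1$ depending only on $r$, the number of sheaves $V$ is at most
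$$(J!)^{b+1}\cdot J\cdot r\cdot 16r^2d\,(C'B^{64})^{r^2Jb+1}.$$
This is at most $B^{A(b+1)}$ if $A$ is large enough in terms of $r$. \qed

\section{Proof of Theorem \ref{Th:Rigid}}

Let $V$ be as in Theorem \ref{Th:Rigid}. Write $E=E(V)$ and let $G$ be the monodromy group. Every element of $G$ is the product of a scalar and an element of $G^\circ$. So $G^\circ$ acts irreducibly, and $V$ is geometrically irreducible by (\ref{Del}.1).

For a matrix $u\in\GL_r$ with eigenvalues $\alpha_1,\dots,\alpha_r$, put
$$f(u)=\sum_{i}\prod_{j\neq i}(\alpha_i-\alpha_j)(\alpha_i^{-1}-\alpha_j^{-1}).$$
This is a symmetric Laurent polynomial with integer coefficients, homogeneous of degree $0$. So it is the difference of the characters of two representations $R_+$, $R_-$ of $\PGL_r$, which depend only on $r$. If all $\alpha_i$ have absolute value $1$, then $f(u)\geq 0$, and $f(u)>0$ exactly when $u$ has a simple eigenvalue.

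Let $k\geq 1$ be the least integer such that
$$q^{k/2}>(2r^2+\dim R_++\dim R_-)(b+1).$$
By minimality,
\begin{equation}\label{Eq:k}
(k+1)\log q\ll\log\big(q(b+1)\big)\ll(b+1)\log q.
\end{equation}

\subsection{The field $E'$}
The first lemma is a simple case of an argument of Deligne \cite[\S 2]{Fin}.

\begin{lemma}\label{Lem:Gen}
The field $E$ is generated by the $t_V(y)$ with $y\in X_0(\F_{q^n})$ and $n\in\{k,k+1\}$.
\end{lemma}

\begin{proof}
Let $\sigma\in\Gal(\Qb/\Q)$ fix these numbers, and let $n\in\{k,k+1\}$. By purity, $t_{V^\vee}$ is the complex conjugate of $t_V$. The geometric coinvariants of $V\otimes V^\vee$ form a line on which $F$ acts trivially. So \eqref{Eq:Sum} gives
$$\sum_{y\in X_0(\F_{q^n})}t_{V^\sigma\otimes V^\vee}(y)=\sum_{y\in X_0(\F_{q^n})}|t_V(y)|^2\geq q^n-r^2(b+1)q^{n/2}>r^2(b+1)q^{n/2}.$$
Applying \eqref{Eq:Sum} to $V^\sigma\otimes V^\vee$, we see that its geometric coinvariants are non-zero. Hence $V^\sigma$ and $V$ are geometrically isomorphic. By Schur's lemma there is a scalar $\zeta$ such that $t_{V^\sigma}(y)=\zeta^m t_V(y)$ for all $m$ and all $y\in X_0(\F_{q^m})$. The inequality above also shows that $t_V$ is not identically zero on $X_0(\F_{q^n})$. Thus $\zeta^k=\zeta^{k+1}=1$, so $\zeta=1$ and $\sigma$ fixes $E$.
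\end{proof}

\begin{lemma}\label{Lem:Simple}
There is a point $y_0\in X_0(\F_{q^k})$ such that $P_{V,y_0}$ has a simple root.
\end{lemma}

\begin{proof}
The representations $R_\pm$ define tame sheaves on $X_0$, pure of weight $0$. The groups $\pi_1(X)$, $\pi_1(X_0)$ and $G^\circ$ have the same Zariski closure in $\PGL_r$. Hence the geometric coinvariants of $R_\pm$ have dimension $\dim R_\pm^{G^\circ}$, and $F$ acts trivially on them.

Let $G_c$ be a maximal compact subgroup of $G^\circ(\C)$, with its Haar probability measure. Then
$$\dim R_+^{G^\circ}-\dim R_-^{G^\circ}=\int_{G_c}f(u)\,du.$$
The highest weight of the irreducible $G^\circ$-module $V$ has multiplicity one. So a generic element of a maximal torus of $G_c$ has a simple eigenvalue. The integral is therefore positive. Being an integer, it is $\geq 1$. Now \eqref{Eq:Sum} gives
$$\sum_{y\in X_0(\F_{q^k})}f(F_y\,|\,V)\geq q^k-(\dim R_++\dim R_-)(b+1)q^{k/2}>0,$$
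and one of the terms is non-zero.
\end{proof}

Fix such a point $y_0$. Write $P=P_{V,y_0}$, let $\alpha$ be a simple root of $P$, and put $E'=E(\alpha)$. Then $[E':E]\leq r$, so $e:=[E':\Q]\leq rd$.

By Lemma \ref{Lem:Gen} and (\ref{Laf}.1), the field $E'$ is generated by algebraic integers of house at most $H=rq^{r(k+1)}$. The $\Q$-span of the monomials of degree $\leq j$ in these generators increases strictly with $j$ until it equals $E'$. Hence $E'$ has a $\Q$-basis consisting of algebraic integers of house $\leq H^{e-1}$. Hadamard's inequality gives $|\Delta_{E'}|\leq e^eH^{2e(e-1)}$. With \eqref{Eq:k}, this proves the first estimate in (\ref{Th:Rigid}.1).

\subsection{The element $\delta$}
Let $U_0$ be the complement in $X_0$ of the closed point below $y_0$. It is affine, and the first Betti number of $U=U_0\otimes\overline{\F}_q$ is at most $b+k$. Since $V$ is geometrically irreducible, $\HH^i_c(U,\End^0V)=0$ for $i\neq 1$. Hence
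$$L(T):=L(U_0,\End^0V,T)=\prod_{i=1}^m(1-\beta_iT)$$
is a polynomial with coefficients in $E$, of degree $m\leq r^2(b+k)$. By (\ref{Del}.2), every $\beta_i$ has house $\leq q^{1/2}$. By (\ref{Laf}.1) and the Euler product, the coefficients of $L(q^{2r}T)$ are algebraic integers. So the $q^{2r}\beta_i$ are algebraic integers too. Put
$$\delta_1=q^{rk(r-1)}P'(\alpha),\qquad \delta_2=q^{(2r+1)m}L(q^{-1})=\prod_{i=1}^m\big(q^{2r+1}-q^{2r}\beta_i\big),\qquad \delta=2rp\,\delta_1\delta_2.$$
Both $\delta_1$ and $\delta_2$ lie in $\cO_{E'}$. The first is non-zero because $\alpha$ is simple, and the second because $|\beta_i|<q$. Their houses are at most $(2q^{rk})^{r-1}$ and $(2q^{2r+1})^m$ respectively. With \eqref{Eq:k} and $e\leq rd$, this proves the second estimate in (\ref{Th:Rigid}.1).

\subsection{The lattice; vanishing of $\HH^0$}\label{Sub:H0}
Let $\lambda\nmid\delta$ be a prime of $E'$, above $\ell$. Write $K=E'_\lambda\subset\Qb_\ell$, with ring of integers $\cO$ and uniformizer $\varpi$. Let $\rho:\pi_1(X_0)\to\GL_r(\Qb_\ell)$ be the $\lambda$-adic companion of $V$. Its traces lie in $K$, by Chebotarev.

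Let $\mathcal{A}$ be the $K$-span of the image of $\rho$, and $\mathcal{R}$ its $\cO$-span. By Burnside's theorem, the image contains a basis of $M_r(\Qb_\ell)$. Since the trace form is non-degenerate and $K$-valued on $\mathcal{A}$, this is also a $K$-basis of $\mathcal{A}$. So $\mathcal{A}\otimes_K\Qb_\ell=M_r(\Qb_\ell)$. As the image of $\rho$ is compact, $\mathcal{R}$ is an $\cO$-order in $\mathcal{A}$.

Write $P(T)=(T-\alpha)Q(T)$. The polynomial $Q$ has coefficients in $\cO$, and $Q(\alpha)=P'(\alpha)$ is a unit because $\lambda\nmid p\delta_1$. Hence
$$\varepsilon=Q(\rho(F_{y_0}))/Q(\alpha)$$
belongs to $\mathcal{R}$. It is the projector onto the eigenline of $\rho(F_{y_0})$ for $\alpha$, so it is an idempotent of rank one. Consequently $\mathcal{A}\varepsilon$ is a $K$-form of $\rho$, and
$$\Lambda=\mathcal{R}\varepsilon\subset\mathcal{A}\varepsilon$$
is a stable lattice. Moreover $\varepsilon\Lambda=\varepsilon\mathcal{R}\varepsilon$ is an $\cO$-order in $K\varepsilon$, hence equals $\cO\varepsilon$.

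Let $v$ be the image of $\varepsilon$ in $\overline{\Lambda}=\Lambda/\varpi\Lambda$. It generates $\overline{\Lambda}$ over $\mathcal{R}$ and spans $\varepsilon\overline{\Lambda}$. An endomorphism of $\overline{\Lambda}$ which commutes with $\pi_1(X_0)$ commutes with $\mathcal{R}$. So it sends $v$ to a multiple of $v$, and is a scalar. Since $\ell\nmid r$, no non-zero scalar has trace zero. This proves (\ref{Th:Rigid}.2) for $i=0$.

\subsection{Vanishing of $\HH^1$}
Put $\mathcal{T}=\End^0(\Lambda)$ and $\overline{\mathcal{T}}=\mathcal{T}/\varpi\mathcal{T}=\End^0(\overline{\Lambda})$. As $\pi_1(U_0)\to\pi_1(X_0)$ is surjective, it is enough to show that $\HH^1(\pi_1(U_0),\overline{\mathcal{T}})=0$. The Hochschild--Serre sequence reads
$$0\to\HH^0(U,\overline{\mathcal{T}})/(F-1)\to\HH^1(\pi_1(U_0),\overline{\mathcal{T}})\to\HH^1(U,\overline{\mathcal{T}})^F\to 0.$$
So we must show that $F-1$ is bijective on the finite groups $\HH^0(U,\overline{\mathcal{T}})$ and $\HH^1(U,\overline{\mathcal{T}})$. On the first it is injective by Subsection \ref{Sub:H0}, hence bijective.

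Let $M=\HH^1(U,\mathcal{T})$, a finitely generated $\cO$-module. Since $U$ is an affine curve, $\HH^2(U,\mathcal{T})=0$, and we have an $F$-equivariant exact sequence
$$\HH^0(U,\overline{\mathcal{T}})\to M\stackrel{\varpi}{\longrightarrow}M\to\HH^1(U,\overline{\mathcal{T}})\to 0.$$
We treat the torsion and the free quotient of $M$ separately.
\begin{itemize}
\item The group $M[\varpi]$ is a quotient of $\HH^0(U,\overline{\mathcal{T}})$, so $F-1$ is bijective on it. Every non-zero submodule of $M_{\mathrm{tors}}$ meets $M[\varpi]$ non-trivially. Hence $F-1$ is injective, and therefore bijective, on the finite module $M_{\mathrm{tors}}$.
\item By Lemma \ref{Lem:Comp}, $\rho$ is geometrically irreducible. So the eigenvalues of $F$ on $\HH^1_c(U,\mathcal{T}\otimes K)$ are the inverse roots $\beta_i$ of $L(T)\in K[T]$. The sheaf $\mathcal{T}\otimes K$ is self-dual, so by Poincar\'e duality the eigenvalues of $F$ on $M\otimes K$ are the $q/\beta_i$. Hence
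$$\det(F-1\,|\,M\otimes K)=\det(F\,|\,M\otimes K)\cdot L(q^{-1}).$$
The first factor is a unit, since $F$ is an automorphism of $M$. The second is a unit, since $\lambda\nmid p\delta_2$. So $F-1$ is bijective on $M/M_{\mathrm{tors}}$.
\end{itemize}
Thus $F-1$ is bijective on $M$, hence on $M/\varpi M=\HH^1(U,\overline{\mathcal{T}})$. This completes the proof of Theorem \ref{Th:Rigid}. \qed

\bigskip
\begin{center}\textbf{PART II: SPARSITY}\end{center}

\section{Small split primes}

\begin{fact}[{\cite[Thm.~1.1]{CT}; see also \cite{Liu}}]\label{Zeta}
For every number field $L$, the Dedekind zeta function $\zeta_L(s)$ has no zero with $\mathrm{Re}(s)>31/32$.
\end{fact}

The passage from a zero-free half-plane to small primes is standard; see \cite{LO}, \cite{FSW}. We give the argument because we need uniformity in the degree.

\begin{lemma}\label{Lem:Primes}
There is an absolute constant $C_0$ with the following property. Let $L$ be a number field of degree $n$, let $0\neq\delta\in\cO_L$, and let
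$$x\geq C_0\Big((n+\log|\Delta_L|)^{32}+\log|\Nm_{L/\Q}(\delta)|\Big).$$
Then $\sum_\lambda\log\Nm\lambda\geq x/8$, the sum being over the split primes $\lambda\nmid\delta$ of $L$ of norm $\leq x$.
\end{lemma}

\begin{proof}
All implied constants in this proof are absolute. Put $D=n+\log|\Delta_L|$. Fix a smooth function $w$ with values in $[0,1]$, supported in $[1/2,1]$, of integral $1/4$. Its Mellin transform $W(s)=\int_0^\infty w(t)t^{s-1}dt$ is entire and rapidly decreasing in vertical strips. We have
$$S:=\sum_{\lambda}\sum_{m\geq 1}w\big((\Nm\lambda)^m/x\big)\log\Nm\lambda=\frac{1}{2\pi i}\int_{\mathrm{Re}(s)=2}-\frac{\zeta_L'}{\zeta_L}(s)\,W(s)\,x^s\,ds,$$
where $\lambda$ runs over all primes of $L$.

Move the line of integration to $\mathrm{Re}(s)=-1/2$. The pole at $s=1$ contributes $x/4$, and the point $s=0$ contributes $O(n)$. By \cite[Lemmas 5.4 and 6.2]{LO}, the number of non-trivial zeros with imaginary part in $[t-1,t+1]$ and the value $|\zeta_L'/\zeta_L(-1/2+it)|$ are both $O(D\log(|t|+2))$. Fact \ref{Zeta} therefore gives
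$$S=x/4+O(x^{31/32}D).$$

The terms in which $(\Nm\lambda)^m$ is not a prime number contribute at most
$$n\sum_{\ell^j\leq x,\ j\geq 2}\log\ell=O(nx^{1/2}).$$
Among the other terms, those in which $\lambda$ divides $\delta$ or the different contribute at most $\log|\Nm_{L/\Q}(\delta)|+\log|\Delta_L|$. All remaining terms come from split primes $\lambda\nmid\delta$ of norm $\leq x$. For $C_0$ large enough, the total of the errors is at most $x/8$.
\end{proof}

\section{Proof of Theorem \ref{Th:Count}}

By Proposition \ref{Prop:Red}, we only have to prove Theorem \ref{Th:Conn}.

\subsection{Uniqueness of lifts} We recall a basic fact of deformation theory.

\begin{lemma}\label{Lem:Lift}
Let $\Pi$ be a profinite group and $\ell$ an odd prime. Let $\rho,\rho':\Pi\to\GL_r(\Z_\ell)$ be continuous representations whose determinants have finite order. Assume that their reductions are both isomorphic to $\overline{\rho}$, and that $\HH^1(\Pi,\End^0\overline{\rho})=0$. Then $\rho\simeq\rho'$.
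\end{lemma}

\begin{proof}
After conjugation, $\rho\equiv\rho'$ modulo $\ell$. The determinants are then equal, because $1+\ell\Z_\ell$ is torsion-free. Suppose that $\rho\equiv\rho'$ modulo $\ell^n$, and write $\rho'=(1+\ell^nz)\rho$. Modulo $\ell$, the function $z$ is a continuous cocycle with values in $\End\,\overline{\rho}$. It has trace zero, since the determinants agree. So it is a coboundary, and conjugating $\rho'$ by a matrix congruent to $1$ modulo $\ell^n$ gives a congruence modulo $\ell^{n+1}$. The product of the successive conjugating matrices converges.
\end{proof}

\subsection{Proof of Theorem \ref{Th:Conn}}
Let $\Omega$ be the set of Galois orbits in $\cL_r(X_0)$ which have at most $d$ elements and contain a projectively connected sheaf. It suffices to show that $|\Omega|\leq 16\,r\,x^{r^2b+1}$.

In each $\omega\in\Omega$ choose a projectively connected $V_\omega$, and let $E'_\omega$, $\delta_\omega$ be given by Theorem \ref{Th:Rigid}. For a prime $\ell$, let $\Omega_\ell$ be the set of pairs $(\omega,\lambda)$, where $\omega\in\Omega$ and $\lambda\nmid\delta_\omega$ is a split prime of $E'_\omega$ above $\ell$. This set is empty if $\ell\mid 2rp$. We count these pairs in two ways.

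By (\ref{Th:Rigid}.1), if $C$ is large enough in terms of $r$, then Lemma \ref{Lem:Primes} applies to every $(E'_\omega,\delta_\omega)$ with the value of $x$ in Theorem \ref{Th:Conn}. Hence
\begin{equation}\label{Eq:Lower}
\sum_{\ell\leq x}|\Omega_\ell|\log\ell\geq|\Omega|\,x/8.
\end{equation}

Now fix $\ell$. To $(\omega,\lambda)\in\Omega_\ell$ attach the isomorphism class of $\Lambda/\ell\Lambda$, with $\Lambda$ as in (\ref{Th:Rigid}.2). By Lemma \ref{Lem:Comp}, this is a representation of $\pi_1^t(X_0)$. It has rank $r$ over $\F_\ell$ and only scalar endomorphisms. The group $\PGL_r(\F_\ell)$ acts freely by conjugation on the homomorphisms $\pi_1^t(X_0)\to\GL_r(\F_\ell)$ with this property. By Fact \ref{Gen}, the number of possible classes is thus at most
$$|\GL_r(\F_\ell)|^{b+1}/|\PGL_r(\F_\ell)|\leq\ell^{r^2b+1}.$$

Suppose that $(\omega,\lambda)$ and $(\omega',\lambda')$ give the same class. Let $\sigma$ and $\sigma'$ be the corresponding embeddings into $\Q_\ell$. By (\ref{Th:Rigid}.2) and Lemma \ref{Lem:Lift}, the two companions are isomorphic, so
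$$\sigma(P_{V_\omega,y})=\sigma'(P_{V_{\omega'},y})\quad\text{for all }y.$$
Then $\sigma'^{-1}\sigma$ is an isomorphism $E(V_\omega)\to E(V_{\omega'})$, and any extension of it to $\Qb$ sends $V_\omega$ to $V_{\omega'}$. So $\omega=\omega'$, and the displayed equality shows that $\sigma$ and $\sigma'$ agree on $E(V_\omega)$. As $[E'_\omega:E(V_\omega)]\leq r$, each class comes from at most $r$ pairs.

Therefore $|\Omega_\ell|\leq r\ell^{r^2b+1}$. Chebyshev's bound $\sum_{\ell\leq x}\log\ell\leq 2x$ and \eqref{Eq:Lower} now give $|\Omega|\,x/8\leq 2r\,x^{r^2b+2}$. This proves Theorem \ref{Th:Conn}, and with it Theorem \ref{Th:Count}. \qed

\subsection{Higher dimension}

\begin{corollary}
Let $Y_0$ be a smooth, projective, geometrically connected variety of positive dimension over $\F_q$, and let $r\geq 1$. There is a constant $A'$, depending only on $Y_0$ and $r$, with the following property. For all $n,d\geq 1$, there are at most $(2dn)^{A'}$ irreducible lisse $\Qb_{\ell_0}$-sheaves of rank $r$ on $Y_0\otimes\F_{q^n}$ with determinant of finite order and trace field of degree $\leq d$.
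\end{corollary}

\begin{proof}
By \cite{Poo}, successive hypersurface sections give a smooth curve $X_0\subset Y_0$ over $\F_q$. By the Lefschetz theorem, it is geometrically connected and its geometric fundamental group surjects onto that of $Y_0$. So restriction to $X_0\otimes\F_{q^n}$ preserves irreducibility and is injective on isomorphism classes. It does not enlarge trace fields. Now apply Theorem \ref{Th:Count}.
\end{proof}

\bigskip
\begin{center}\textbf{PART III: GROWTH}\end{center}

\section{Proof of Theorem \ref{Th:Growth}}

\subsection{Projective trace fields}\label{Sub:Proj}
For $n\geq 1$ write $X_n=X_0\otimes\F_{q^n}$. An irreducible tame local system on $X$ fixed by $F^n$ extends to a Weil sheaf on $X_n$, uniquely up to a constant twist. This twist can be chosen so that the extension lies in $\cL_r(X_n)$ \cite[1.3.4, 1.3.14]{Weil2}.

Consider the geometrically irreducible members of all the sets $\cL_r(X_n)$. Call two of them, $V$ and $V'$, \emph{projectively equivalent} if $V'|_X\simeq V|_X\otimes\chi$ for some rank one local system $\chi$ on $X$. Comparing determinants shows that $\chi$ has finite order, so that it descends to some $X_m$. By Schur's lemma and a second comparison of determinants, $V$ and $V'$ then differ, on some $X_m$, by a character of finite order.

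This last condition can be read off from Frobenius polynomials, and is preserved by $\Gal(\Qb/\Q)$. Hence $\Gal(\Qb/\Q)$ acts on the set of projective equivalence classes. By definition, $\Epr(\cV)$ is the fixed field of the stabilizer of the class determined by $\cV$. It is contained in the trace field of every member of this class.

\subsection{Counting classes}
From now on, $X_0$ is projective of genus $g\geq 2$, so $b=2g$. Let $A$ be the constant of Theorem \ref{Th:Count}. In this section, implied constants depend only on $g$ and $r$.

\begin{lemma}\label{Lem:Classes}
The $\cV\in\cE_r(X_0)$ with $[\Epr(\cV):\Q]\leq d$ lie in $O\big((d\log q)^{A(2g+1)}\big)$ projective equivalence classes.
\end{lemma}

\begin{proof}
The group $\pi_1(X)^{\mathrm{ab}}$ is torsion-free, so its characters of finite order form a divisible group. As $\det\cV$ has finite order, some twist of $\cV$ has trivial determinant. The set of such twists has at most $r^{2g}$ elements, and Frobenius permutes it. So each of them is fixed by $F^n$, where $n=(r^{2g})!$. Each extends to a sheaf on $X_n$ with trivial determinant, in at least one and at most $r$ ways.

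Thus the set $\Sigma$ of members of $\cL_r(X_n)$ which have trivial determinant and lie in the class of $\cV$ satisfies $1\leq|\Sigma|\leq r^{2g+1}$. It is stable under $\Gal(\Qb/\Epr(\cV))$. So the trace fields of its members have degree $\leq r^{2g+1}d$. Distinct classes give disjoint sets $\Sigma$, and the lemma follows from Theorem \ref{Th:Count} for $X_n$.
\end{proof}

\begin{lemma}\label{Lem:Size}
A projective equivalence class contains $O(q^g)$ elements of $\cE_r(X_0)$.
\end{lemma}

\begin{proof}
Suppose that $\cV$ and $\cV\otimes\chi$ are both fixed by Frobenius. Then $\psi=F^*\chi\otimes\chi^{-1}$ satisfies $\cV\otimes\psi\simeq\cV$. Such a $\psi$ is a constituent of $\End\,\cV$, which leaves at most $r^2$ possibilities. For a given $\psi$, any two solutions $\chi$ differ by a rank one local system fixed by Frobenius. By class field theory, there are $|\mathrm{Pic}^0_{X_0}(\F_q)|\leq(1+\sqrt{q})^{2g}$ of those.
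\end{proof}

\subsection{End of the proof}

\begin{fact}[{\cite[Th.~1.1]{Yu}; \cite{Dr81} for $r=2$}]\label{Yu}
One has $|\cE_r(X_0)|=q^{(g-1)r^2+1}\big(1+O(q^{-1/2})\big)$.
\end{fact}

The uniformity in $X_0$ and $p$ comes from the form of Yu's theorem. It expresses $|\cE_r(X_0)|$ as a polynomial in the Weil numbers of $X_0$ which depends only on $g$ and $r$, and whose only term of top weight is $q^{(g-1)r^2+1}$.

Put $c=1/(5A)$ and $d=q^c$. Since $2g+1\leq 5(g-1)$, we have $d^{A(2g+1)}\leq q^{g-1}$. By Lemmas \ref{Lem:Classes} and \ref{Lem:Size} and Fact \ref{Yu}, for large $q$ the proportion of $\cV\in\cE_r(X_0)$ with $[\Epr(\cV):\Q]\leq q^c$ is
$$\ll\frac{(\log q)^{A(2g+1)}\,q^{g-1}\,q^{g}}{q^{(g-1)r^2+1}}=(\log q)^{A(2g+1)}\,q^{-(g-1)(r^2-2)}.$$
As $r^2-2\geq 2$, this proportion is at most $q^{1-g}$ once $q$ is large in terms of $g$ and $r$. \qed

\section{Four-punctured lines and Drinfeld modular Jacobians}

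For a prime $\mathfrak{p}$ of $\F_q[t]$, let $J_0(\mathfrak{p})$ be the Jacobian of the Drinfeld modular curve of level $\Gamma_0(\mathfrak{p})$. It is an abelian variety over $\F_q(t)$. Fix a square root of $q$ in $\Qb$, which defines the Tate twist $(-1/2)$. We use the following known results.

\begin{fact}\label{Rank2}\leavevmode
\begin{itemize}
\item (\ref{Rank2}.1) \cite[\S 7]{DF} Let $X_0\subset\PP^1_{\F_q}$ be the complement of an \'etale divisor of degree $4$. Exactly $q$ elements of $\cE_2(X_0)$ have non-trivial unipotent local monodromy at all four punctures.
\item (\ref{Rank2}.2) \cite{Dr74}, \cite{GR} The first $\Qb_{\ell_0}$-cohomology group of $J_0(\mathfrak{p})$ is a direct sum $\bigoplus_iV_i(-1/2)$. The $V_i$ are pairwise non-isomorphic members of $\cL_2(\PP^1_{\F_q}\setminus\{\mathfrak{p},\infty\})$, with trivial determinant and non-trivial unipotent local monodromy at $\mathfrak{p}$ and $\infty$.
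\item (\ref{Rank2}.3) \cite{Gek} If $\mathfrak{p}$ has degree $n$, the dimension of $J_0(\mathfrak{p})$ is $(q^n-q)/(q^2-1)$ for $n$ odd and $(q^n-q^2)/(q^2-1)$ for $n$ even.
\end{itemize}
\end{fact}

The determinant of a local system in (\ref{Rank2}.1) is unramified on $\PP^1$, hence trivial. Its two extensions to $X_0$ with trivial determinant differ by a sign twist. So they have the same trace field, which we call the trace field of the local system.

\begin{corollary}\label{Cor:Rank2}
There is an absolute constant $q_0$ such that the following hold for $q\geq q_0$.
\begin{itemize}
\item (\ref{Cor:Rank2}.1) For every $X_0$ as in (\ref{Rank2}.1), at most $q^{9/10}$ of the $q$ local systems have a trace field of degree $\leq q^{1/1000}$.
\item (\ref{Cor:Rank2}.2) Let $\mathfrak{p}$ be a prime of degree $n$, with $3\leq n\leq q^{1/100}$. The simple isogeny factors of $J_0(\mathfrak{p})$ over $\F_q(t)$ of dimension $\leq q^{1/1000}$ have total dimension at most $q^{-1/10}\dim J_0(\mathfrak{p})$.
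\end{itemize}
\end{corollary}

\begin{proof}
An irreducible algebraic subgroup of $\SL_2$ containing a non-trivial unipotent element is $\SL_2$. So all the sheaves in question are projectively connected.

Apply Theorem \ref{Th:Conn} with $r=2$, $d=2q^{1/1000}$ and $3\leq b\leq q^{1/100}$. Then $x\ll q^{0.064}(\log q)^{32}$, so $x\leq q^{0.065}$ for large $q$. The number of projectively connected $V\in\cL_2(X_0)$ with $[E(V):\Q]\leq d$ is thus at most
\begin{equation}\label{Eq:Rank2}
64\,q^{0.001+0.065(4b+1)}=64\,q^{0.26\,b+0.066}\leq q^{\,b-2.1}.
\end{equation}
The last inequality holds for large $q$, because $0.74\,b-2.166\geq 0.054$. Taking $b=3$ gives (\ref{Cor:Rank2}.1).

For (\ref{Cor:Rank2}.2), take $X_0=\PP^1_{\F_q}\setminus\{\mathfrak{p},\infty\}$, so that $b=n$. Consider a simple factor of $J_0(\mathfrak{p})$ of dimension $a$. By (\ref{Rank2}.2), its cohomology is the sum of $a$ of the $V_i(-1/2)$. Its Frobenius polynomials have rational coefficients, so $\Gal(\Qb/\Q(\sqrt{q}))$ permutes these $V_i$. Hence $[E(V_i):\Q]\leq 2a$ for each of them.

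The $V_i$ are pairwise non-isomorphic. So, by \eqref{Eq:Rank2}, the factors of dimension $\leq q^{1/1000}$ have total dimension at most $q^{n-2.1}$. Finally, $\dim J_0(\mathfrak{p})\geq q^{n-2}$ by (\ref{Rank2}.3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BPR} S. Bettin, C. Perret-Gentil and M. Radziwi{\l}{\l}, \emph{A note on the dimension of the largest simple Hecke submodule}, arXiv:1810.02006.

\bibitem{BV} E. Breuillard and P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. \textbf{223} (2019), 195--249.

\bibitem{Cad} A. Cadoret, \emph{Ultraproduct Weil II for curves and $\overline{\Z}_\ell$-compagnons}, preprint.

\bibitem{CHT} A. Cadoret, C.-Y. Hui and A. Tamagawa, \emph{Geometric monodromy -- semisimplicity and maximality}, Ann. of Math. \textbf{186} (2017), 205--236.

\bibitem{CT} Cureton and Thorner, preprint on the quasi-Riemann hypothesis for Dedekind zeta functions, version 2 (2026). Its Theorem 1.1 is restated in arXiv:2610.37179, \S 3.1.

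\bibitem{Weil2} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{Fin} P. Deligne, \emph{Finitude de l'extension de $\Q$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. \textbf{12} (2012), 497--514.

\bibitem{DF} P. Deligne and Y. Flicker, \emph{Counting local systems with principal unipotent local monodromy}, Ann. of Math. \textbf{178} (2013), 921--982.

\bibitem{Dr74} V. Drinfeld, \emph{Elliptic modules}, Math. USSR-Sb. \textbf{23} (1974), 561--592.

\bibitem{Dr81} V. Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. \textbf{15} (1981), 294--295.

\bibitem{FSW} C. Frei, E. Sofos and M. Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

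\bibitem{Gek} E.-U. Gekeler, \emph{\"Uber Drinfeld'sche Modulkurven vom Hecke-Typ}, Compositio Math. \textbf{57} (1986), 219--236.

\bibitem{GR} E.-U. Gekeler and M. Reversat, \emph{Jacobians of Drinfeld modular curves}, J. Reine Angew. Math. \textbf{476} (1996), 27--93.

\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem{HM} H. Hida and Y. Maeda, \emph{Non-abelian base change for totally real fields}, Pacific J. Math., special issue (1997), 189--217.

\bibitem{Kon} M. Kontsevich, \emph{Notes on motives in finite characteristic}, in: Algebra, arithmetic, and geometry, Vol.~II, Progr. Math. \textbf{270}, Birkh\"auser, 2009, 213--247.

\bibitem{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002), 1--241.

\bibitem{LO} J. Lagarias and A. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in: Algebraic number fields, Academic Press, 1977, 409--464.

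\bibitem{Lam1} Y. H. J. Lam, \emph{Boundedness of trace fields of rank two local systems}, arXiv:2210.13563.

\bibitem{Lam2} Y. H. J. Lam, \emph{Motivic local systems on curves and Maeda's conjecture}, arXiv:2211.06120.

\bibitem{LS} M. Lipnowski and G. Schaeffer, \emph{Detecting large simple rational Hecke modules for $\Gamma_0(N)$ via congruences}, arXiv:1610.09690.

\bibitem{Litt} D. Litt, \emph{Arithmetic representations of fundamental groups, II: finiteness}, Duke Math. J. \textbf{170} (2021), 1851--1897.

\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{OAI} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\mathrm{Re}\,s>7/8$}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{Poo} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004), 1099--1127.

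\bibitem{Rib} K. Ribet, \emph{A modular construction of unramified $p$-extensions of $\Q(\mu_p)$}, Invent. Math. \textbf{34} (1976), 151--162.

\bibitem{Serre} J.-P. Serre, \emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. \textbf{10} (1997), 75--102.

\bibitem{Wes} T. Weston, \emph{Unobstructed modular deformation problems}, Amer. J. Math. \textbf{126} (2004), 1237--1252.

\bibitem{Yu} H. Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. \textbf{197} (2023), 423--531; arXiv:1807.04659.

\end{thebibliography}

\end{document}
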